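\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Law}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eqdist}{\stackrel{\mathrm{law}}{=}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The Lyapunov spectrum of Kac-type particle systems]{Self-similar solutions to kinetic-type equations and the Lyapunov spectrum of Kac-type particle systems}
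\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The kinetic-type equation $\partial_t\mu_t+\mu_t=Q(\mu_t)$ with binary collisions is the mean-field limit of $N$ particles that interact in random pairs through a random $2\times2$ matrix. We determine the limit as $N\to\infty$ of the whole Lyapunov spectrum of this system. The matrix need not be positive, and its law need not have a density or be rotation invariant. The exponent of rank $\varrho N$ converges to the scaling exponent of the unique self-similar solution with flux $\varrho$ of a forward-backward pair of kinetic-type equations. For collision matrices whose entries and determinant are bounded away from zero and infinity, the upper edge of the spectrum is the minimum of the spectral function on $(0,2]$. In the regime beyond the boundary case, the limiting distribution of the exponents has an essential singularity there. At most one exponent stays above the edge, and we identify its limit. This establishes, for these systems, the three-phase formula predicted by Cook and Derrida for products of sparse random matrices.
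\end{abstract}

\maketitle

\section{Introduction}

Let $C=(C_{kl})_{k,l=1,2}$ be a random invertible matrix with real or complex entries, and consider $N$ particles with states $V_1,\dots,V_N$. Every ordered pair $(i,j)$, $i\ne j$, collides at rate $1/(2(N-1))$, so that every particle collides at rate one. A collision acts by
\begin{equation*}
(V_i,V_j)\mapsto(C_{11}V_i+C_{12}V_j,\ C_{21}V_i+C_{22}V_j),
\end{equation*}
with a fresh copy of $C$ each time. Since $(i,j)$ and $(j,i)$ collide at the same rate, we may and do assume that the law of $C$ is unchanged when the indices $1$ and $2$ are exchanged. Put $(A_1,A_2):=(C_{11},C_{12})$. The mean-field limit of the system is the kinetic-type evolution equation
\begin{equation}\label{eq:kinetic}
\partial_t\mu_t+\mu_t=Q(\mu_t),\qquad Q(\mu)=\Law(A_1Z_1+A_2Z_2),
\end{equation}
where $Z_1,Z_2$ are i.i.d.\ with law $\mu$ and independent of $C$. Its spectral function is
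\begin{equation*}
F(\theta):=\frac{\Phi(\theta)}{\theta},\qquad \Phi(\theta):=\E\big[|A_1|^\theta+|A_2|^\theta\big]-1 .
\end{equation*}

The particle system is linear: $V(t)=M_tV(0)$, where $M_t$ is a product of random $N\times N$ matrices. Write $s_1(M)\ge\dots\ge s_N(M)$ for the singular values of a matrix $M$. Under the assumptions below, the subadditive ergodic theorem shows that the \emph{Lyapunov exponents}
\begin{equation*}
\lambda_{k,N}:=\lim_{t\to\infty}\frac1t\log s_k(M_t),\qquad 1\le k\le N,
\end{equation*}
exist almost surely and in $L^1$ and are deterministic. We find their limits as $N\to\infty$.

\subsection{Motivation and related models}

If $C$ is a random rotation, we obtain Kac's model of a gas \cite{Kac}, and all exponents vanish. This is no longer so when energy is not conserved. Examples are the inelastic Kac model \cite{PT}, the one-dimensional inelastic Maxwell gas, where $C_{11}=C_{22}=1-C_{12}=1-C_{21}\in(0,1)$, and the models of wealth redistribution in \cite{MT}, where $C$ describes a risky trade between two agents. For convergence of such systems to \eqref{eq:kinetic} on bounded time intervals, see \cite{CF}.

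At fixed $N$, the long-time behavior is described by the Lyapunov exponents. The first is the growth rate of the states. The gap between the first two is the rate at which the direction of $V(0)$ is forgotten, and the sum of the first $k$ is the growth rate of $k$-dimensional volumes. Whether the distribution of the exponents of a large system has a limit is a classical question \cite{Ruelle,EW,Sinai}, and computing exponents from kinetic equations is a theme in the physics of dilute gases \cite{vZ}. It is thus natural to ask what the self-similar asymptotics of \eqref{eq:kinetic} say about the particle system when $t\to\infty$ is taken before $N\to\infty$.

\subsection{State of the art, assumptions and results}

For nonnegative weights, the self-similar asymptotics of \eqref{eq:kinetic} were obtained in \cite{BCG,BL}, in the boundary case in \cite{BBM}, and beyond the boundary case by Buraczewski, Kolesko and Meiners \cite{BKM}. In the last of these papers $F$ has a minimizer $\vartheta<2$, and $\mu_0$ has a finite moment of some order $\gamma\in(\vartheta,2]$ and is centered if $\gamma>1$. Under non-lattice and moment conditions, $\mu_t$ then lives on the scale $t^{-3/(2\vartheta)}e^{F(\vartheta)t}$, and its limiting profile solves
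\begin{equation}\label{eq:smoothing}
Z\eqdist U^{F(\vartheta)}(A_1Z_1+A_2Z_2).
\end{equation}
Here and below, $U$ is uniform on $(0,1)$ and independent of everything else.

Limiting Lyapunov spectra are known for rotation invariant ensembles \cite{Newman} and for full matrices with i.i.d.\ entries \cite{IN}; see \cite{Kargin} for the analogue in free probability. For sparse matrices, Cook and Derrida \cite{CD} predicted that the top exponent converges to the free energy of a directed polymer on a tree, which has three phases when the weights are not positive. The tree model was solved by Derrida, Evans and Speer \cite{DES}. To our knowledge, the limiting spectrum of Kac-type systems has been neither computed nor shown to exist.

Put
\begin{equation*}
b:=2+4\max\Big\{\big|\log|\det C|\big|,\ \max_{k,l}\big|\log|C_{kl}|\big|\Big\}.
\end{equation*}
We use the following assumptions.
\begin{enumerate}
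\item[\textbf{(A1)}] $\E[e^{\epsilon b}]<\infty$ for some $\epsilon>0$.
\item[\textbf{(A2)}] $\Prob(C\text{ is unitary})<1$.
\item[\textbf{(A3)}] $b$ is bounded.
\end{enumerate}
Assumption (A1) asks for a small positive and a small negative moment of the entries and the determinant. It holds in the inelastic Kac model. Assumption (A2) only excludes the trivial case, and (A3) is used only at the edge of the spectrum. The law of $C$ may be finitely supported, or even a point mass.

Equation \eqref{eq:kinetic} follows a single trajectory. To describe a positive fraction of all directions, we replace it by a pair of equations. For $x_1,x_2,y>0$, let
\begin{equation}\label{eq:Gamma}
\Gamma_C(x_1,x_2,y):=\min_{z\in\C}\big\{|C_{11}-zC_{21}|^2x_1+|C_{12}-zC_{22}|^2x_2+|z|^2y\big\}.
\end{equation}
If two independent Gaussian states with variances $x_1,x_2$ collide, this is the conditional variance of the first outgoing state given an observation of the second with noise of variance $y$. Write $\Gamma_+:=\Gamma_C$ and $\Gamma_-:=\Gamma_{C^{-1}}$. For laws $\mu,\nu$ on $(0,\infty)$, take independent $X_1,X_2\sim\mu$ and $Y_1,Y_2\sim\nu$, independent of $C$, and set
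\begin{equation*}
Q_+(\mu,\nu):=\Law(\Gamma_+(X_1,X_2,Y_2)),\qquad Q_-(\mu,\nu):=\Law(\Gamma_-(Y_1,Y_2,X_2)).
\end{equation*}
The pair of equations is
\begin{equation}\label{eq:FB}
\partial_t\mu_t+\mu_t=Q_+(\mu_t,\nu_t),\qquad -\partial_t\nu_t+\nu_t=Q_-(\mu_t,\nu_t).
\end{equation}
Looking for solutions $\mu_t=\Law(e^{2\lambda t}X)$, $\nu_t=\Law(e^{2\lambda t}Y)$ leads to the next definition.

\begin{definition}
A \emph{self-similar solution} with \emph{exponent} $\lambda\in\R$ is a pair of independent $(0,\infty)$-valued random variables $X,Y$ such that
\begin{equation}\label{eq:RDE}
X\eqdist U^{2\lambda}\,\Gamma_+(X_1,X_2,Y_2),\qquad Y\eqdist U^{-2\lambda}\,\Gamma_-(Y_1,Y_2,X_2),
\end{equation}
where the $X_j$ and $Y_j$ are independent copies of $X$ and $Y$, independent of $C$. Its \emph{flux} is $\E[X/(X+Y)]$.
\end{definition}

The following two theorems are the main results.

\begin{theorem}\label{Thm:selfsimilar}
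Suppose that (A1) and (A2) hold. For each $\varrho\in(0,1)$ there is a self-similar solution with flux $\varrho$. It is unique in law up to multiplication of $X$ and $Y$ by a common constant. Its exponent $\lambda(\varrho)$ is a bounded, continuous and strictly decreasing function of $\varrho$.
\end{theorem}

\begin{theorem}\label{Thm:spectrum}
Suppose that (A1) and (A2) hold. If $k_N/N\to\varrho\in(0,1)$, then
\begin{equation*}
\lim_{N\to\infty}\lambda_{k_N,N}=\lambda(\varrho).
\end{equation*}
In particular, $\frac1N\sum_k\delta_{\lambda_{k,N}}$ converges weakly to the law of $\lambda(U)$. This law has no atoms, and its support is a compact interval.
\end{theorem}

We turn to the upper edge. The lower edge is covered by the same statements, since replacing $C$ by $(C^*)^{-1}$ reflects the spectrum. Under (A3), the function $\theta^2F'(\theta)=\theta\Phi'(\theta)-\Phi(\theta)$ starts from $-1$ and is constant or strictly increasing. Hence $F$ has a unique minimizer on $(0,2]$, which we denote by $\vartheta$ from now on. Put
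\begin{equation*}
\lambda_*:=F(\vartheta)=\min_{0<\theta\le2}F(\theta),\qquad m:=\E[A_1+A_2]-1.
\end{equation*}

\begin{theorem}\label{Thm:edge}
Suppose that (A2) and (A3) hold. Then $\lambda(\varrho)\uparrow\lambda_*$ as $\varrho\downarrow0$. Moreover:
\begin{enumerate}[(i)]
\item If $\vartheta<2$, then
$\displaystyle\lambda_*-\lambda(\varrho)\sim\frac{\pi^2\vartheta\,\Phi''(\vartheta)}{2\log^2\varrho}$.
\item If $F'(2)<0$, then $\lambda_*-\lambda(\varrho)=O(\varrho^c)$ for some $c>0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{Thm:top}
Suppose that (A2) and (A3) hold. If $k_N\ge2$ and $k_N/N\to0$, then $\lambda_{k_N,N}\to\lambda_*$. Further,
\begin{equation*}
\lim_{N\to\infty}\lambda_{1,N}=\begin{cases}\lambda_*&\text{if }\vartheta\le1,\\ \max\{\lambda_*,\re m\}&\text{if }\vartheta>1.\end{cases}
\end{equation*}
\end{theorem}

The three possible limits, $\re m$, $F(2)$ and $F(\vartheta)$ with $\vartheta<2$, are the three phases of \cite{CD,DES}.

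These results place the theorem of \cite{BKM} at the edge of the spectrum. Its rate $F(\vartheta)$ is the upper end of the bulk. In its regime $\vartheta<2$, the limiting proportion of exponents above $\lambda_*-\delta$ is
\begin{equation*}
\exp\Big(-(\pi+o(1))\sqrt{\vartheta\Phi''(\vartheta)/(2\delta)}\Big)\quad\text{as }\delta\downarrow0,
\end{equation*}
whereas for $F'(2)<0$ it is at least a power of $\delta$. Equation \eqref{eq:smoothing} is a degenerate form of \eqref{eq:RDE}. Indeed, normalize $X$ to have median one and let $\varrho\downarrow0$. By \eqref{eq:tight} below, $X$ is tight in $(0,\infty)$ and $Y\to\infty$ in probability. Since $\Gamma_+(x_1,x_2,\infty)=|A_1|^2x_1+|A_2|^2x_2$, for real weights every limit point $X$ gives a solution of \eqref{eq:smoothing}, namely $\sqrt X$ times an independent standard normal variable.

Consider, for instance, a market that conserves wealth in the mean. Then $C$ has positive entries and $m=\Phi(1)=0$. If $\vartheta<1$, the decay rate of wealth in the finite market tends to $F(\vartheta)<0$, and the gap $\lambda_{1,N}-\lambda_{2,N}$ closes. If $\vartheta>1$, then $\lambda_{1,N}\to0$ and $\lambda_{2,N}\to\lambda_*<0$. The isolated exponent belongs to the mean wealth, which is removed in \cite{BKM} by centering $\mu_0$.

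\subsection{Representation of the dynamics: the collision graph}

Throughout, $K$ and $c$ are positive constants that may change from line to line. They depend only on the law of $C$ unless an index says otherwise.

Draw a line $\{i\}\times[0,T]$ for each particle and glue two lines together at each of their collisions. The collisions are the vertices of the \emph{collision graph}, and the pieces into which they cut the lines are its edges. Each vertex has two incoming and two outgoing edges. A trajectory of the system is an assignment of numbers to the edges such that, at each vertex, the outgoing pair is the image of the incoming pair under the collision matrix.

The \emph{forward cone} $\mathcal C_i$ over a time interval starts as $\{i\}$, and whenever one of its members collides, the partner joins it. Let $B_i$ be the sum of the values of $b$ over these collisions. Backward cones are defined by reversing time. The growth of a cone is dominated by a Yule process. Hence, on intervals of length at most $T$,
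\begin{equation}\label{eq:cone}
\E[|\mathcal C_i|^2]+\E[B_i^2]\le K_T\quad\text{for all }N .
\end{equation}

For a subspace $\cV\subset\C^N$ with orthonormal basis $v_1,\dots,v_k$, put $\vol(M|\cV):=|Mv_1\wedge\dots\wedge Mv_k|$. The maximum over such $\cV$ is $\|{\wedge^k}M\|=s_1(M)\cdots s_k(M)$. For $S\subset\{1,\dots,N\}$, let $\C^S$ be the coordinate subspace and $e_S$ the corresponding unit multivector.

\begin{lemma}\label{Lem:UI}
Under (A1), there is a function $\psi$ with $\psi(R)\to0$ as $R\to\infty$ such that
\begin{equation*}
\E\bigg[\sum_{j=1}^N\big(|\log s_j(M_T)|-RT\big)_+\bigg]\le NT\psi(R)\quad\text{for all }N\ge2,\ T\in\N,\ R>0.
\end{equation*}
\end{lemma}

\begin{proof}
We have $\sum_j(\log s_j(M)-R)_+=\max_{0\le k\le N}(\log\|{\wedge^k}M\|-kR)$. By submultiplicativity, applied to $M_T$ and its inverse, it suffices to treat $T=1$. A collision multiplies volumes by at most $e^b$, and only the collisions in the cones of the particles in $S$ affect $e_S$. Thus $\vol(M_1|\C^S)\le\exp(\sum_{i\in S}B_i)$, and the maximum above is at most
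\begin{equation*}
\log\sum_S\prod_{i\in S}e^{B_i-R}=\sum_i\log(1+e^{B_i-R}).
\end{equation*}
The same bound holds for $(M_1^*)^{-1}$, which is the product of the matrices $(C^*)^{-1}$ along the same graph. Now use \eqref{eq:cone}.
\end{proof}

Theorem \ref{Thm:selfsimilar} is proved in Section \ref{sec:selfsimilar}. In Section \ref{sec:reduction} we show that the limits $t\to\infty$ and $N\to\infty$ may be exchanged. In Section \ref{sec:fixed} we compute the limit with $N\to\infty$ taken first and deduce Theorem \ref{Thm:spectrum}. Sections \ref{sec:edge} and \ref{sec:top} treat the edge.

Several of the ideas have precedents. The system \eqref{eq:FB} is a cavity recursion of the kind used for operators on trees and sparse matrices \cite{AAT,RP,BoL}. Combining monotonicity with a conservation law is familiar from \cite{CT}, and for cavity equations from \cite{Salez}. Lemma \ref{Lem:twist} is related to the asymptotic freeness over the diagonal of permutation invariant matrices \cite{Au}. The sine test functions of Section \ref{sec:edge} come from the cutoff argument of Brunet and Derrida \cite{BD}. The constant in Theorem \ref{Thm:edge}(i) is theirs, with $1/\varrho$ in the role of the population size; see also \cite{BG}.

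\section{Existence and uniqueness of self-similar solutions}\label{sec:selfsimilar}

In this section we assume (A1) and (A2) and prove Theorem \ref{Thm:selfsimilar}.

\subsection{Properties of the collision maps}

Let $a_{kl}:=|C_{kl}|^2$, $\Delta:=|\det C|^2$ and $\Sigma:=C\diag(x_1,x_2)C^*$. The minimum in \eqref{eq:Gamma} is attained only at $z=\Sigma_{12}/(\Sigma_{22}+y)$ and equals $\Sigma_{11}-|\Sigma_{12}|^2/(\Sigma_{22}+y)$. Hence
\begin{equation}\label{eq:explicit}
\begin{split}
\Gamma_+(x_1,x_2,y)&=\frac{(a_{11}x_1+a_{12}x_2)y+\Delta x_1x_2}{y+a_{21}x_1+a_{22}x_2},\\
\Gamma_-(y_1,y_2,x)&=\frac{(a_{22}y_1+a_{12}y_2)x+y_1y_2}{\Delta x+a_{21}y_1+a_{11}y_2}.
\end{split}
\end{equation}
By \eqref{eq:Gamma}, both maps are nondecreasing in each variable and homogeneous of degree one. By \eqref{eq:explicit}, they are comparable with the median of their three arguments:
\begin{equation}\label{eq:median}
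e^{-b}\med\le\Gamma_\pm\le e^b\med .
\end{equation}
It follows from \eqref{eq:explicit} and \eqref{eq:median} that they extend to continuous maps $[0,\infty]^3\to[0,\infty]$. Further, $\Gamma_C$ is the $(1,1)$ entry of $(\Sigma^{-1}+\diag(0,1/y))^{-1}$, so that
\begin{equation}\label{eq:energy}
\frac1{\Gamma_C(x_1,x_2,y)}=\min\Big\{\frac{|v_1|^2}{x_1}+\frac{|v_2|^2}{x_2}+\frac{|(Cv)_2|^2}{y}:\ v\in\C^2,\ (Cv)_1=1\Big\}.
\end{equation}

Put $p(x,y):=x/(x+y)$. The next lemma is the conservation law for the flux.

\begin{lemma}\label{Lem:conservation}
Let $X_1,X_2\sim\mu$, $Y_1,Y_2\sim\nu$ and $C$ be independent, where $\mu,\nu$ are laws on $(0,\infty)$. If $h$ is a bounded symmetric function of $X_1,X_2,Y_1,Y_2$, then
\begin{equation*}
\E\big[h\,p(\Gamma_+(X_1,X_2,Y_2),Y_1)\big]=\E\big[h\,p(X_1,\Gamma_-(Y_1,Y_2,X_2))\big].
\end{equation*}
\end{lemma}

\begin{proof}
Let $Z:=1+\sum_{k,l}a_{kl}X_l/Y_k+\Delta X_1X_2/(Y_1Y_2)$. By \eqref{eq:explicit}, $Zp(\Gamma_+,Y_1)$ is the sum of the terms of $Z$ that contain $Y_1$, and $Zp(X_1,\Gamma_-)$ is the sum of those that contain $X_1$. Thus
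\begin{equation*}
p(\Gamma_+,Y_1)-p(X_1,\Gamma_-)=(a_{12}X_2/Y_1-a_{21}X_1/Y_2)/Z .
\end{equation*}
This changes sign when the indices $1$ and $2$ are exchanged.
\end{proof}

For a solution of \eqref{eq:FB} and a bounded function $f$, the product rule gives
\begin{equation}\label{eq:derivative}
\frac{\mathrm d}{\mathrm dt}\langle f,\mu_t\otimes\nu_t\rangle=\big\langle f,\ Q_+(\mu_t,\nu_t)\otimes\nu_t-\mu_t\otimes Q_-(\mu_t,\nu_t)\big\rangle .
\end{equation}
By the lemma, the flux $\langle p,\mu_t\otimes\nu_t\rangle$ is constant in time.

\subsection{Existence}

\begin{proposition}\label{Prop:existence}
There is a constant $K$ such that, for every $\varrho\in(0,1)$, there is a self-similar solution with flux $\varrho$, exponent $|\lambda|\le K$ and
\begin{equation}\label{eq:tight}
\int_\R\big(G^2(1-G)^2+H^2(1-H)^2\big)(r)\dd r\le K,
\end{equation}
where $G(r):=\Prob(\log X>r)$ and $H(r):=\Prob(\log Y>r)$.
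\end{proposition}

Note that \eqref{eq:tight} makes $\log X$ and $\log Y$ tight around their medians.

\begin{proof}
We work with $\xi=\log X$ and $\eta=\log Y$, and write $\gamma_\pm$ for $\Gamma_\pm$ in logarithmic coordinates. Let $E:=-\log U$, and let $[\,\cdot\,]$ be the projection onto $[-R,R]$. By the Schauder--Tychonoff theorem, there is a pair of laws on $[-R,R]$ such that
\begin{equation}\label{eq:clipped}
\xi\eqdist[\gamma_+(\xi_1,\xi_2,\eta_2)-2\lambda E],\qquad\eta\eqdist[\gamma_-(\eta_1,\eta_2,\xi_2)+2\lambda E],
\end{equation}
where $\lambda:=R(J-\varrho)$ and $J:=\E[p(e^\xi,e^\eta)]$. We shall let $R\to\infty$.

\emph{Step 1: the exponent is bounded.} Take $\epsilon\le1$ as in (A1) and define $\Lambda$ by $1+2\epsilon\Lambda=4\E[e^{\epsilon b}]$. Suppose that $\lambda>\Lambda$. Since $\gamma_+\le\max\{\xi_1,\xi_2\}+b$, we get $\E[e^{\epsilon\xi}]\le e^{-\epsilon R}+\frac12\E[e^{\epsilon\xi}]$. The same inequality holds for $-\eta$. Hence $J\le\E[e^{\epsilon(\xi-\eta)}]\le4e^{-2\epsilon R}$, which for large $R$ contradicts $J>\varrho$. The case $\lambda<-\Lambda$ is symmetric. So $|\lambda|\le\Lambda$ for large $R$, and $J\to\varrho$.

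\emph{Step 2: tightness.} We apply Lemma \ref{Lem:conservation} at the two ends of an edge. Take independent triples $(\xi_1,\xi_2,\eta_2)$ and $(\eta_1',\eta_2',\xi_2')$ of independent copies of $\xi$ and $\eta$, with ordered values $m_1\le m_2\le m_3$ and $m_1'\le m_2'\le m_3'$. Using independent matrices $C$ and $C'$, respectively, set
\begin{gather*}
\hat\xi:=\gamma_+(\xi_1,\xi_2,\eta_2),\qquad\hat\eta:=\gamma_-(\eta_1',\eta_2',\xi_2'),\\
\xi_1':=[\hat\xi-2\lambda E],\qquad\eta_1:=[\hat\eta+2\lambda E],\\
\tau:=\tanh\big((\hat\xi-\eta_1)/2\big),\qquad\tau':=\tanh\big((\xi_1'-\hat\eta)/2\big).
\end{gather*}
By \eqref{eq:clipped}, the vectors $(C,\xi_1,\xi_2,\eta_1,\eta_2)$ and $(C',\xi_1',\xi_2',\eta_1',\eta_2')$ have independent components and the same law. Let $h$ be the mean of the two middle values among $\xi_1,\xi_2,\eta_1,\eta_2$, and define $h'$ likewise. Since $2p(e^\xi,e^\eta)-1=\tanh((\xi-\eta)/2)$, Lemma \ref{Lem:conservation} gives
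\begin{equation}\label{eq:transport}
\E[\tau]=\E[\tau'],\qquad\E[h\tau]=\E[h'\tau'].
\end{equation}

Let $\beta:=b+b'+2\Lambda E$ and $d:=m_2-m_2'$. By \eqref{eq:median}, $\hat\xi$ and $\xi_1'$ lie within $\beta$ of $m_2$, while $\hat\eta$ and $\eta_1$ lie within $\beta$ of $m_2'$. Therefore $\tau$ and $\tau'$ differ from $\sgn d$ by at most $\delta:=2\min\{1,e^{2\beta-|d|}\}$, and $(|d|+\beta)\delta\le K\beta$. Up to errors of at most $\beta$,
\begin{equation*}
2h=m_2+\med(m_1,m_2',m_3),\qquad2h'=m_2'+\med(m_1',m_2,m_3').
\end{equation*}
In particular, $h$ and $h'$ lie within $\beta/2$ of the interval between $m_2$ and $m_2'$. Distinguishing the cases $d\ge0$ and $d<0$, we also find $2(h-h')\sgn d\ge S-2\beta$, where
\begin{equation*}
S:=(m_1-m_2')_++(m_2-m_3')_++(m_1'-m_2)_++(m_2'-m_3)_+ .
\end{equation*}
Consequently, $(h-h')\tau\ge S/2-K\beta$.

If $\tau>\tau'$, then one of the two projections has lowered its argument, so $\xi_1'=R$ or $\eta_1=R$. This forces $h'\ge-|d|-2\beta$. Similarly, $h'\le|d|+2\beta$ if $\tau<\tau'$. In both cases $h'(\tau-\tau')\ge-K\beta$. Thus $h\tau-h'\tau'\ge S/2-K\beta$, and \eqref{eq:transport} yields $\E[S]\le K$. On the other hand, by the independence of the two triples,
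\begin{equation*}
\E[S]\ge\int\Big(G^2(1-H)^2(H+1-G)+H^2(1-G)^2(G+1-H)\Big)\dd r .
\end{equation*}
The integrand is at least $\frac12(G^2(1-G)^2+H^2(1-H)^2)$. So \eqref{eq:tight} holds for the laws in \eqref{eq:clipped}.

\emph{Step 3: removing the projection.} Since $J\to\varrho\in(0,1)$, the medians of $\xi$ and $\eta$ stay at a bounded distance. Shift both variables by the median of $\xi$ and pass to a subsequence along which the laws, the exponents and the shifted intervals converge. The limit has flux $\varrho$ and satisfies \eqref{eq:tight} by Fatou's lemma. It solves \eqref{eq:clipped} with $[\,\cdot\,]$ the projection onto $\R$ or onto a half-line. In the second case $\tau-\tau'$ has a fixed sign and vanishes only if neither projection is active. As $\E[\tau]=\E[\tau']$ still holds, the projections are almost surely inactive. This is \eqref{eq:RDE}.
\end{proof}

\subsection{Uniqueness}

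\begin{proposition}\label{Prop:uniqueness}
Let $(X,Y)$ and $(X',Y')$ be self-similar solutions with exponents $\lambda\ge\lambda'$ and fluxes $\varrho,\varrho'$. If $\lambda>\lambda'$, then $\varrho<\varrho'$. If $\lambda=\lambda'$, then $(X,Y)\eqdist(rX',rY')$ for some $r>0$.
\end{proposition}

\begin{proof}
Apply the two recursions \eqref{eq:RDE}, with the same $C$ and $U$, to a coupling of $X,X'$ and a coupling of $Y,Y'$. This is a continuous self-map of the compact convex set of pairs of couplings, so it has a fixed point. Let $(X,X')$ and $(Y,Y')$ be independent with these laws. For $s>0$, put
\begin{equation*}
J_s(t):=\E\Big[p\big(e^{2\lambda t}X\vee se^{2\lambda't}X',\ e^{2\lambda t}Y\vee se^{2\lambda't}Y'\big)\Big].
\end{equation*}
Formula \eqref{eq:derivative} applies to the bivariate laws and shows that $J_s$ is continuously differentiable. Write $\mathbf x=(X_1,X_2,Y_2)$ and $\mathbf y=(Y_1,Y_2,X_2)$, and similarly with primes. Then
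\begin{align*}
J_s'(0)&=\E\big[p\big(\Gamma_+(\mathbf x)\vee\Gamma_+(s\mathbf x'),\,Y_1\vee sY_1'\big)\big]\\
&\quad-\E\big[p\big(X_1\vee sX_1',\,\Gamma_-(\mathbf y)\vee\Gamma_-(s\mathbf y')\big)\big].
\end{align*}
If we take the maxima inside $\Gamma_\pm$, the first term increases and the second decreases, and the two become equal by Lemma \ref{Lem:conservation}. Hence $J_s'(0)\le0$, with equality only if
\begin{equation}\label{eq:max}
\Gamma_+(\mathbf x\vee s\mathbf x')=\Gamma_+(\mathbf x)\vee\Gamma_+(s\mathbf x')\quad\text{a.s.}
\end{equation}
By homogeneity, a time shift amounts to a change of $s$, so $J_s$ is nonincreasing. If $\lambda>\lambda'$, then $J_s(-\infty)=\varrho'$ and $J_s(\infty)=\varrho$, whence $\varrho\le\varrho'$.

Suppose now that $\varrho=\varrho'$ or $\lambda=\lambda'$. Then every $J_s$ is constant. By continuity, \eqref{eq:max} holds almost surely for all $s$ at once. Take $s=\Gamma_+(\mathbf x)/\Gamma_+(\mathbf x')$ and let $z$ be the minimizer in \eqref{eq:Gamma} for $\mathbf x\vee s\mathbf x'$. By \eqref{eq:max}, $z$ is also the minimizer for $\mathbf x$ and for $s\mathbf x'$. Moreover, these two vectors agree in every coordinate whose coefficient in \eqref{eq:Gamma} is nonzero. At most one of the three coefficients vanishes, because $\det C$ and all $C_{kl}$ are nonzero. Hence, almost surely, at least two of the independent ratios
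\begin{equation*}
r_1:=X_1/X_1',\qquad r_2:=X_2/X_2',\qquad r_3:=Y_2/Y_2'
\end{equation*}
equal $s$.

If $\lambda\ne\lambda'$, the law of $r_1$ has no atoms, owing to the factor $U^{2(\lambda-\lambda')}$. This is a contradiction. So $\lambda=\lambda'$, which proves the first assertion.

It remains to show that $r_1$ and $r_3$ equal the same constant. The law of $r_1$ is purely atomic, since otherwise the three ratios would be distinct with positive probability. If the claim fails, there is therefore an $r$ such that the event $\{r_1=r_2=r\ne r_3\}$ has positive probability. This event is independent of $C$. On it, $s=r$ and $z=0$, that is,
\begin{equation*}
C_{11}\overline{C_{21}}X_1+C_{12}\overline{C_{22}}X_2=0 .
\end{equation*}
Conditionally on the event, $X_1,X_2,C$ are independent, so $X_1/X_2$ is constant. Hence $X$ equals a constant $x_0$ on $\{X/X'=r\}$, and the rows of $C$ are almost surely orthogonal. Since $X$ has an atom, $\lambda=0$. Thus $(\Gamma_+(\mathbf x),\Gamma_+(\mathbf x'))$ has the law of $(X,X')$. On our event its ratio is $r$, so $x_0=\Gamma_+(\mathbf x)=(a_{11}+a_{12})x_0$. By symmetry both rows of $C$ have norm one almost surely, contrary to (A2).
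\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:selfsimilar}]
Only the continuity of $\lambda(\cdot)$ remains to be shown. Let $\varrho_n\to\varrho\in(0,1)$. By \eqref{eq:tight}, the corresponding solutions, normalized by the median of $X$, are tight. Every limit point is a self-similar solution with flux $\varrho$, so its exponent is $\lambda(\varrho)$.
\end{proof}

\section{Reduction to bounded time intervals}\label{sec:reduction}

Let $\zeta$ be uniform on the unit circle and independent of $C$, and put
\begin{equation*}
\tilde C:=\diag(\zeta,1)\,C\,\diag(\bar\zeta,1).
\end{equation*}
We call $\tilde C$ the \emph{twisted} collision matrix and write $\tilde M_t$ for the associated product. Twisting changes neither $b$ nor $\Gamma_\pm$, and it preserves our assumptions. This section is devoted to the following statement, in which $T$ runs through $\N$.

\begin{proposition}\label{Prop:reduction}
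Under (A1),
\begin{equation*}
\limsup_{T\to\infty}\,\limsup_{N\to\infty}\,\max_{k\le N}\frac1N\bigg(\frac1T\E\big[\log\|{\wedge^k}\tilde M_T\|\big]-\sum_{j=1}^k\lambda_{j,N}\bigg)\le0 .
\end{equation*}
\end{proposition}

We first show that twisting does not affect the growth of volumes at leading order.

\begin{lemma}\label{Lem:twist}
For fixed $T$, uniformly over all subspaces $\cV\subset\C^N$,
\begin{equation*}
\E[\log\vol(M_T|\cV)]=\E[\log\vol(\tilde M_T|\cV)]+o(N).
\end{equation*}
\end{lemma}

\begin{proof}
Twist each collision independently with probability $\alpha$, call the product $M$, and let $g(\alpha):=\E[\log\vol(M|\cV)]$. Insert an additional collision with matrix $C$ at a uniform time and between a uniform pair $(i,j)$. Let $\rho(C)$ be the factor by which this changes the squared volume. Since the collisions form a Poisson process,
\begin{equation*}
g'(\alpha)=\frac{NT}4\,\E\big[\log\rho(\tilde C)-\log\rho(C)\big].
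\end{equation*}
We show that the expectation tends to $0$, uniformly in $\alpha$ and $\cV$.

Let $M'$ be the product of the collisions after the inserted one. Let $u$ and $w$ be the $N\times2$ matrices formed by columns $i$ and $j$ of $M'$ and of $(M'^*)^{-1}$, respectively. The insertion multiplies $M$ from the left by $G:=I+uLw^*$, where $L:=C-I$. If $\Pi$ is the orthogonal projection onto $M\cV$, then $\rho(C)=\det(I+\Pi(G^*G-I))$, that is,
\begin{equation}\label{eq:rho}
\rho(C)=\det\bigg(I_4+\begin{pmatrix}0&L\\L^*&L^*u^*uL\end{pmatrix}\begin{pmatrix}u^*\Pi u&u^*\Pi w\\w^*\Pi u&w^*\Pi w\end{pmatrix}\bigg).
\end{equation}
If $u^*u$ and the four blocks containing $\Pi$ are diagonal, then \eqref{eq:rho} is invariant under conjugation of $L$ by diagonal unitary matrices, and so $\rho(\tilde C)=\rho(C)$.

Consider cones over the time interval after the insertion. The $i$th columns of $M'$ and $(M'^*)^{-1}$ are supported in $\mathcal C_i$ and have norm at most $e^{B_i}$. Hence the entries of the five blocks are tight. Each off-diagonal entry is bounded by
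\begin{equation*}
e^{B_i+B_j}\Big(\sum_{l\in\mathcal C_i,\ l'\in\mathcal C_j}|P_{ll'}|^2\Big)^{1/2}\quad\text{with }P=\Pi\text{ or }P=I .
\end{equation*}
Let $n_l$ be the size of the backward cone of $l$, which is the number of forward cones containing $l$. Summing the expression in parentheses over all $i,j$ gives
\begin{equation*}
\sum_{l,l'}n_ln_{l'}|P_{ll'}|^2\le\sum_ln_l^2,
\end{equation*}
because the rows of $P$ have norm at most one. By \eqref{eq:cone}, the right-hand side has mean $O(N)$. Since $(i,j)$ is uniform among $N(N-1)$ pairs, the off-diagonal entries tend to $0$ in probability. Thus $\rho(\tilde C)-\rho(C)\to0$ in probability.

Finally, $G$ is the identity on a subspace of codimension two, and $G^{-1}=I+u(C^{-1}-I)w^*$. Therefore $|\log\rho(C)|\le K(b+B_i+B_j)$, and the same holds for $\tilde C$. This bound is bounded in $L^2$, so the difference of the logarithms tends to $0$ in $L^1$.
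\end{proof}

To exclude cancellations in the twisted system we use Mahler's inequality \cite{Mahler}. Let $P$ be a polynomial of degree at most two in each of $n$ variables, and let $\zeta_1,\dots,\zeta_n$ be independent and uniform on the unit circle. Then every coefficient $a$ of $P$ satisfies
\begin{equation}\label{eq:Mahler}
\E[\log|P(\zeta_1,\dots,\zeta_n)|]\ge\log|a|-n\log2 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{Prop:reduction}]
Fix $\epsilon,R>0$ and put $\tau:=2/\epsilon^2$. Consider the event that, for any two disjoint sets of at least $\epsilon N$ particles, there is a collision between them during $[0,\tau]$. It fails with probability at most $4^Ne^{-\tau\epsilon^2N}\to0$.

Let $\cV$ have dimension $k$ and unit $k$-vector $\mathbf v$. Write $\tilde M_{T+\tau}=B\tilde M_\tau$, where $B$ is an independent copy of $\tilde M_T$. The law of $B$ is invariant under conjugation by diagonal unitary matrices. Hence
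\begin{equation*}
\vol(\tilde M_{T+\tau}|\cV)\eqdist\vol(B\Theta\tilde M_\tau|\cV),
\end{equation*}
where $\Theta$ is an independent diagonal matrix of i.i.d.\ uniform phases. We condition on $B$ and on the untwisted collisions in $[0,\tau]$. Only $\Theta$ and the phases $\zeta$ of these collisions remain random.

Choose $k$-sets $S$ and $S'$ with
\begin{equation*}
|\langle e_S,\mathbf v\rangle|\ge2^{-N},\qquad\vol(B|\C^{S'})\ge2^{-N}\|{\wedge^k}B\| .
\end{equation*}
Take a maximal matching between $S\setminus S'$ and $S'\setminus S$ among the pairs that collide during $[0,\tau]$. Place tokens on the lines in $S$ at time $0$. Let each matched token pass to its partner's line at their first collision, and let all other tokens stay on their lines. The tokens end on a set $S''$. On the event above, $n:=|S'\setminus S''|\le\epsilon N$, so $\E[n]\le\epsilon N+o(N)$. Choose a $k$-set $I$ such that the minor $\det B_{I,S''}$ has modulus at least $2^{-N}\vol(B|\C^{S''})$.

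We now expand $\langle e_I,\wedge^k(B\Theta\tilde M_\tau)\mathbf v\rangle$ as a sum over all possible motions of $k$ tokens, with at most one token on each line. Up to sign, a collision of $(i,j)$ contributes the factor
\begin{itemize}
\item $1$ or $\det C$, if neither or both of the lines carry a token;
\item $C_{11}$ or $C_{22}$, if a single token stays on line $i$ or line $j$;
\item $\bar\zeta C_{21}$ or $\zeta C_{12}$, if a single token passes from $i$ to $j$ or from $j$ to $i$.
\end{itemize}
The sum is a Laurent polynomial in the phases, with exponents in $\{-1,0,1\}$. The exponents of the entries of $\Theta$ determine the final positions of the tokens, and those of the $\zeta$'s determine all moves. Thus different motions give different monomials. The coefficient belonging to our motion has modulus at least
\begin{equation*}
4^{-N}\vol(B|\C^{S''})\,e^{-\sum b},
\end{equation*}
where the sum runs over all collisions in $[0,\tau]$. Their expected number is $N\tau/2$. Multiplying the Laurent polynomial by the product of the $\zeta$'s and applying \eqref{eq:Mahler}, we obtain
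\begin{equation*}
\E[\log\vol(\tilde M_{T+\tau}|\cV)]\ge\E[\log\vol(B|\C^{S''})]-K(1+\tau)N .
\end{equation*}

If $\cV_0$ has codimension $n$ in $\cV_1$, then $\vol(M|\cV_1)\le\vol(M|\cV_0)\|{\wedge^n}M\|$ for any $M$. Apply this to $B$ and $\C^{S'\cap S''}\subset\C^{S'}$, and to $B^{-1}$ and $B\C^{S'\cap S''}\subset B\C^{S''}$. It follows that
\begin{align*}
\log\vol(B|\C^{S''})&\ge\log\vol(B|\C^{S'})-\log\|{\wedge^n}B\|-\log\|{\wedge^n}B^{-1}\|\\
&\ge\log\vol(B|\C^{S'})-2nRT-\sum_j\big(|\log s_j(B)|-RT\big)_+ .
\end{align*}
With Lemmas \ref{Lem:UI} and \ref{Lem:twist} we arrive at
\begin{multline*}
\E[\log\vol(M_{T+\tau}|\cV)]\\
\ge\E[\log\|{\wedge^k}\tilde M_T\|]-K(1+\tau)N-NT\big(2\epsilon R+\psi(R)\big)-o(N),
\end{multline*}
uniformly in $k$ and $\cV$. The logarithm of the volume is additive along a product, and successive time blocks are independent. Hence the right-hand side is also a lower bound for $(T+\tau)\sum_{j\le k}\lambda_{j,N}$. Divide by $N(T+\tau)$ and note that $|\E[\log\|{\wedge^k}\tilde M_T\|]|\le KNT$ by Lemma \ref{Lem:UI}. The claim follows on letting $N\to\infty$, $T\to\infty$, $\epsilon\to0$ and $R\to\infty$, in this order.
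\end{proof}

\section{Convergence on bounded time intervals}\label{sec:fixed}

We assume (A1) and (A2). Together with Proposition \ref{Prop:reduction}, the next result gives Theorem \ref{Thm:spectrum}. Again $T\in\N$.

\begin{proposition}\label{Prop:fixed}
We have
\begin{equation*}
\lim_{T\to\infty}\,\limsup_{N\to\infty}\,\E\int_0^1\Big|\frac1T\log s_{\lceil\varrho N\rceil}(M_T)-\lambda(\varrho)\Big|\dd\varrho=0 .
\end{equation*}
\end{proposition}

Fix a self-similar solution with flux $\varrho$ and exponent $\lambda$, and let $(\mu_t,\nu_t)$ be the corresponding solution of \eqref{eq:FB}. Take $x_1,\dots,x_N\sim\mu_0$ and $y_1,\dots,y_N\sim\nu_T$, independent of each other and of the collisions. Put
\begin{equation*}
H:=\diag(y_i^{-1/2})\,M_T\,\diag(x_i^{1/2}).
\end{equation*}

\begin{lemma}\label{Lem:trace}
For fixed $T$, as $N\to\infty$,
\begin{equation*}
\frac1N\sum_{j=1}^N\frac{s_j(H)^2}{1+s_j(H)^2}\to\varrho\quad\text{in probability.}
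\end{equation*}
\end{lemma}

\begin{proof}
Give a trajectory the energy $\sum_i|V_i(0)|^2/x_i+\sum_i|V_i(T)|^2/y_i$. Write the minimal energy subject to $V_i(0)=1$ as $1/x_i+1/\hat y_i$. Its reciprocal is the $i$th diagonal entry of the inverse of the energy form, which is $x_i((I+H^*H)^{-1})_{ii}$. Therefore
\begin{equation}\label{eq:trace}
\sum_j\frac{s_j(H)^2}{1+s_j(H)^2}=\sum_ip(x_i,\hat y_i).
\end{equation}

Explore the collision graph for $n$ generations, starting from the first edge of line $i$. With probability tending to one as $N\to\infty$, each collision found brings in a new particle, so that the explored graph is a tree. The minimal energy increases if the trajectory is required to vanish on the edges of generation $n$ and on all unexplored edges. It decreases if we drop the energy of these edges and the constraints at all unexplored vertices. Thus
\begin{equation*}
\underline y_i^{(n)}\le\hat y_i\le\overline y_i^{(n)},
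\end{equation*}
where the two bounds come from minimization problems on a finite tree.

These problems are solved recursively. If the value $v$ is prescribed on an edge, the minimal energy of the branch that it leads into is $|v|^2$ divided by a number attached to the edge. For an edge that leads to time $0$ or time $T$ on line $j$, this number is $x_j$ or $y_j$. For the edges of generation $n$ it is taken to be $0$ in the first problem and $\infty$ in the second. For an edge that leads backward (forward) in time to a vertex, \eqref{eq:energy} shows that it is $\Gamma_+$ (respectively $\Gamma_-$) of the numbers on the three other edges of that vertex. The values $0$ and $\infty$ are covered by monotone limits in these finite-dimensional quadratic problems.

As $N\to\infty$, the lines met in the exploration carry independent Poisson processes of rate one. The limiting laws of $\underline y_i^{(n)}$ and $\overline y_i^{(n)}$ are therefore obtained by iterating the following map $n$ times. It acts on families $(\alpha_t,\beta_t)_{0\le t\le T}$ of laws on $[0,\infty]$ by
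\begin{equation}\label{eq:iteration}
\begin{split}
\alpha_t'&=e^{-t}\mu_0+\int_0^te^{-(t-s)}Q_+(\alpha_s,\beta_s)\dd s,\\
\beta_t'&=e^{-(T-t)}\nu_T+\int_t^Te^{-(s-t)}Q_-(\alpha_s,\beta_s)\dd s .
\end{split}
\end{equation}
The iteration starts from $(\delta_0,\delta_0)$ or from $(\delta_\infty,\delta_\infty)$, and one reads off the second component at $t=0$. The explorations from two distinct particles are asymptotically independent. So, by Chebyshev's inequality, the averages over $i$ of $p(x_i,\underline y_i^{(n)})$ and $p(x_i,\overline y_i^{(n)})$ converge in probability to the corresponding expectations.

The map \eqref{eq:iteration} is continuous and preserves the stochastic order. Its iterates therefore converge monotonically to a smallest and a largest fixed point, and the fixed point $(\mu_t,\nu_t)$ lies between them. It suffices to show that $\langle p,\mu_0\otimes\beta_0\rangle=\varrho$ for both extremal fixed points $(\alpha_t,\beta_t)$.

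By \eqref{eq:median},
\begin{equation*}
\alpha_t(\{0,\infty\})\le2\int_0^t\alpha_s(\{0,\infty\})\dd s,
\end{equation*}
so $\alpha_t$ is carried by $(0,\infty)$. The same holds for $\beta_t$. Thus $(\alpha_t,\beta_t)$ solves \eqref{eq:FB}, and its flux is constant in time. For the largest fixed point, the monotonicity of $p$ gives
\begin{equation*}
\langle p,\mu_0\otimes\beta_0\rangle\le\varrho\le\langle p,\alpha_T\otimes\nu_T\rangle .
\end{equation*}
The outer terms are its fluxes at times $0$ and $T$, so both equal $\varrho$. For the smallest fixed point the inequalities are reversed. In view of \eqref{eq:trace}, the proof is complete.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:fixed}]
Given $\epsilon>0$, choose $R\ge1$ such that $X$ and $Y$ each lie outside $[1/R,R]$ with probability less than $\epsilon/2$. Define $H'$ like $H$, after replacing by $1$ those of the numbers $x_i$ and $e^{-2\lambda T}y_i$ that lie outside this interval. Then
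\begin{equation*}
|\log s_j(H')-\log s_j(M_T)+\lambda T|\le\log R\quad\text{for all }j.
\end{equation*}
With probability tending to one, $H-H'$ has rank at most $\epsilon N$. By interlacing, the averages in Lemma \ref{Lem:trace} for $H$ and $H'$ then differ by at most $\epsilon$.

Since $R$ does not depend on $T$, the following holds for all large $T$, with probability tending to one as $N\to\infty$. At most $(\varrho+3\epsilon)N$ singular values of $M_T$ exceed $e^{(\lambda+\epsilon)T}$, and at least $(\varrho-3\epsilon)N$ exceed $e^{(\lambda-\epsilon)T}$. Apply this to fluxes slightly below and slightly above a given $\varrho$ and use the continuity of $\lambda(\cdot)$. We see that, for each $\varrho$, the integrand in the proposition tends to $0$ in probability as first $N$ and then $T$ tends to infinity. Lemma \ref{Lem:UI} provides uniform integrability with respect to $\Prob\otimes\mathrm d\varrho$.
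\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:spectrum}]
By subadditivity, $\sum_{j\le k}\lambda_{j,N}\le T^{-1}\E[\log\|{\wedge^k}M_T\|]$. Proposition \ref{Prop:reduction} gives the reverse bound with $\tilde M_T$ in place of $M_T$. Proposition \ref{Prop:fixed} applies to both products, with the same function $\lambda(\cdot)$. Hence
\begin{equation*}
\frac1N\sum_{j\le\varrho N}\lambda_{j,N}\to\int_0^\varrho\lambda(r)\dd r\quad\text{for all }\varrho\in(0,1).
\end{equation*}
The theorem follows because $\lambda_{j,N}$ is nonincreasing in $j$ and $\lambda(\cdot)$ is continuous.
\end{proof}

\section{The edge of the spectrum}\label{sec:edge}

From now on we assume (A2) and (A3). Let $(X,Y)$ be the self-similar solution with flux $\varrho$ and exponent $\lambda=\lambda(\varrho)$, normalized so that $0$ is a median of $\log X$. Let $D$ be a median of $\log Y$. Since $\varrho\ge\frac14p(1,e^D)$, we have $D\to\infty$ as $\varrho\to0$, and we take $\varrho$ so small that $D>0$.

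By \eqref{eq:explicit}, $(1/Y,1/X)$ is a self-similar solution for $C^{\mathsf T}$, with the same exponent and flux. As $C^{\mathsf T}$ has the same $\Phi$, every estimate for $X$ also holds for $e^D/Y$. Put
\begin{equation*}
\kappa(s):=\Phi(2s)-2\lambda s,\qquad S:=a_{11}X_1+a_{12}X_2 .
\end{equation*}
From \eqref{eq:Gamma} and \eqref{eq:explicit},
\begin{equation}\label{eq:linear}
\frac S{1+KS/Y_2}\le\Gamma_+(X_1,X_2,Y_2)\le S .
\end{equation}

\begin{lemma}\label{Lem:moment}
If $s>0$ and $1+2\lambda s\ge\epsilon>0$, then $\E[X^s]\le K_{s,\epsilon}\,\E[(X\wedge e^D)^s]$.
\end{lemma}

\begin{proof}
Let $f(x):=x^s\wedge n$ and $W:=\med(X_1,X_2,Y_2)$. By \eqref{eq:RDE} and \eqref{eq:median}, $\E[f(X)]\le K'\E[f(W)]$, where $K'$ depends on $s$ and $\epsilon$ but not on $n$. We have $\Prob(W>x)\le2\Prob(X>x)$, and also
\begin{equation*}
\Prob(W>x)\le\Prob(X>x)\big(\Prob(X>x)+2\Prob(Y>x)\big).
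\end{equation*}
By \eqref{eq:tight}, there is an $R=R(K')$ such that the last factor is at most $1/(2K')$ for $x\ge e^{D+R}$. Hence
\begin{equation*}
\E[f(X)]\le\tfrac12\E[f(X)]+2K'\,\E[(X\wedge e^{D+R})^s].
\end{equation*}
Now let $n\to\infty$.
\end{proof}

Define
\begin{equation*}
u(r):=1-\E[\exp(-e^{-r}X)],\qquad\tilde u(r):=1-\E[\exp(-e^r/Y)].
\end{equation*}
Then $0\le-u'\le u$ and $u(r)\asymp\E[1\wedge e^{-r}X]$. Consider the operator
\begin{equation*}
\mathcal Au(r):=\E[u(r-\log a_{11})+u(r-\log a_{12})]-u(r)+2\lambda u'(r).
\end{equation*}

\begin{lemma}\label{Lem:KPP}
We have $0\le\mathcal Au\le K(u+\tilde u)u$.
\end{lemma}

\begin{proof}
The first equation in \eqref{eq:FB} gives $u-2\lambda u'=1-\E[\exp(-e^{-r}\Gamma_+)]$. Therefore
\begin{equation*}
\mathcal Au(r)=\E[u(r-\log a_{11})u(r-\log a_{12})]+\E\big[\exp(-e^{-r}\Gamma_+)-\exp(-e^{-r}S)\big].
\end{equation*}
Both terms are nonnegative, and the first is at most $Ku(r)^2$. For the second we use
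\begin{equation*}
e^{-z/(1+\delta z)}-e^{-z}\le K(1\wedge\delta)(1\wedge z),\qquad z,\delta>0.
\end{equation*}
This is clear for $\delta\ge1$. For $\delta<1$, the left-hand side is at most $\delta z^2e^{-z/2}$ if $\delta z\le1$, and at most $e^{-1/(2\delta)}$ otherwise. Take $z=e^{-r}S$ and $\delta=Ke^r/Y_2$, which are independent, and apply \eqref{eq:linear}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:edge}]
\emph{Step 1: the location of the edge.} Suppose that $\kappa(s)<0$ for some $s\in(0,1]$. Then $1+2\lambda s>\Phi(2s)+1>0$, so $\E[X^s]<\infty$ by Lemma \ref{Lem:moment}. But
\begin{equation*}
(1+2\lambda s)\E[X^s]=\E[\Gamma_+^s]\le\E[S^s]\le(\Phi(2s)+1)\E[X^s],
\end{equation*}
a contradiction. Hence $\lambda\le\lambda_*$.

Next, consider an interval $[r,r+\ell]\subset[\ell,D-\ell]$ with $\ell\ge1$, and let
\begin{equation*}
s:=\ell^{-1}\log\big(u(r)/u(r+\ell)\big)\in[0,1].
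\end{equation*}
For bounded $a$, the average of $\log u(\cdot-a)-\log u$ over the interval is $sa+O(1/\ell)$. The average of $u'/u$ is $-s$. By Jensen's inequality, the average of $\mathcal Au/u$ is thus at least $\kappa(s)-K/\ell$. Lemma \ref{Lem:KPP} yields
\begin{equation}\label{eq:slope}
\kappa(s)\le K\big(1/\ell+u(\ell)+\tilde u(D-\ell)\big).
\end{equation}
By \eqref{eq:tight}, the right-hand side tends to $0$ as $\ell\to\infty$, uniformly in $\varrho$. Let $\varrho\to0$ and then $\ell\to\infty$. We find an $s\in[0,1]$ with $\Phi(2s)\le2\lambda(0+)s$, and $s>0$ because $\Phi(0)=1$. Therefore $\lambda(0+)=\lambda_*$. We write $\delta:=\lambda_*-\lambda$.

\emph{Step 2: the flux when $\vartheta<2$.} Put $s_*:=\vartheta/2$. We have $\kappa(s)\ge\Phi(2s)-2\lambda_*s$, and on $[0,1]$ the latter function is nonnegative and vanishes only at $s_*$. So, for every $\epsilon>0$, there is an $\ell$ for which \eqref{eq:slope} forces $|s-s_*|\le\epsilon$. Adding up over consecutive intervals and using $|u'|\le u$ on the remaining pieces, we get
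\begin{equation}\label{eq:decay}
|\log u(r)+s_*r|\le\epsilon r+K_\epsilon,\qquad|\log\tilde u(D-r)+s_*r|\le\epsilon r+K_\epsilon
\end{equation}
for $0\le r\le D$. Since $\varrho\asymp\E[u(\log Y)]$ and $\Prob(\log Y\le r)\le K\tilde u(r)$,
\begin{equation*}
c\,u(D)\le\varrho\le K\Big(\tilde u(0)+\sum_{0\le n\le D}u(n)\tilde u(n+1)+u(D)\Big).
\end{equation*}
By \eqref{eq:decay}, it follows that
\begin{equation}\label{eq:flux}
\log\varrho\sim-s_*D .
\end{equation}

We also need to know that $u$ decays faster beyond $D$. Since $1+2\lambda_*s_*=\Phi(\vartheta)+1>0$, we can fix $s_1\in(s_*,1)$ with $1+2\lambda_*s_1>0$. Lemma \ref{Lem:moment} and \eqref{eq:decay} give $\E[X^{s_1}]\le e^{(s_1-s_*+o(1))D}$. Hence, for fixed $\epsilon>0$,
\begin{equation}\label{eq:beyond}
u((1+\epsilon)D)\le e^{-s_1(1+\epsilon)D}\,\E[X^{s_1}]\le e^{-(s_*+\epsilon s_1+o(1))D}.
\end{equation}

\emph{Step 3: proof of (i).} The adjoint of $\mathcal A$ satisfies $\mathcal A^*e^{zr}=\kappa(z)e^{zr}$, and $\kappa$ is entire. We have $\kappa(s_*)=\vartheta\delta$, $\kappa'(s_*)=2\delta$ and $\kappa''(s_*)=4\Phi''(\vartheta)>0$. Apply the implicit function theorem to $\operatorname{Im}\kappa(\alpha+\mathrm i\omega)/\omega$. For small $\delta$ and $\omega$, it gives an $\alpha=s_*+O(\delta+\omega^2)$ such that $\Lambda:=\kappa(\alpha+\mathrm i\omega)$ is real, and then
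\begin{equation}\label{eq:eigenvalue}
\Lambda=\vartheta\delta-2\Phi''(\vartheta)\omega^2+O\big((\delta+\omega^2)^2\big).
\end{equation}
Given a long interval $[r_0,r_1]$, take $\omega:=\pi/(r_1-r_0)$. Let $g(r):=e^{\alpha r}\sin(\omega(r-r_0))$ on $[r_0,r_1]$ and $g:=0$ elsewhere. The sine is negative just outside the interval, and the jumps in $\mathcal A^*$ are bounded. Hence $\mathcal A^*g=\Lambda g+g_0$ almost everywhere, where $0\le g_0(r)\le Ke^{\alpha r}$ and $g_0$ is supported within a bounded distance of $\{r_0,r_1\}$. Thus
\begin{equation}\label{eq:test}
\int g\,\mathcal Au=\Lambda\int gu+\int g_0u .
\end{equation}

First take the interval $[\sqrt D,D-\sqrt D]$. There $\mathcal Au\le Ke^{-c\sqrt D}u$ by Lemma \ref{Lem:KPP} and \eqref{eq:decay}. So \eqref{eq:test} gives $\Lambda\le Ke^{-c\sqrt D}$, and \eqref{eq:eigenvalue} gives
\begin{equation*}
\limsup_{\varrho\to0}\vartheta\delta D^2\le2\pi^2\Phi''(\vartheta).
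\end{equation*}
Next take $[-\epsilon D,(1+\epsilon)D]$. The left-hand side of \eqref{eq:test} is nonnegative. The contribution of $[0,1]$ shows that $\int gu\ge c_\epsilon$. By $u\le1$ and \eqref{eq:beyond}, $\int g_0u\le e^{-c\epsilon D}$ for small $\varrho$. So $\Lambda\ge-K_\epsilon e^{-c\epsilon D}$, and
\begin{equation*}
\liminf_{\varrho\to0}\vartheta\delta D^2\ge2\pi^2\Phi''(\vartheta)/(1+2\epsilon)^2 .
\end{equation*}
Letting $\epsilon\to0$ and inserting \eqref{eq:flux} proves (i).

\emph{Step 4: proof of (ii).} Now $\lambda_*=F(2)$. Fix $s\in(1,2)$ with $F(2s)<F(2)$. For small $\varrho$ we have $\kappa(s)\le-c$, so $\E[X^s]<\infty$ by Lemma \ref{Lem:moment}. Rescale the solution so that $\E[X]=1$. From $\Gamma_+\le S$ and $(x+y)^s\le x^s+y^s+(2xy)^{s/2}$ we get
\begin{equation*}
-\kappa(s)\E[X^s]\le K\,\E[X^{s/2}]^2\le K .
\end{equation*}
Thus $\E[X^s]\le K$, and H\"older's inequality gives $\Prob(X>1/2)\ge c$. Consequently, $\E[1\wedge Y^{-1}]\le K\varrho$. Taking expectations in \eqref{eq:RDE} and using \eqref{eq:linear}, we find for $t\ge1$
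\begin{equation*}
2\delta=\E[S-\Gamma_+]\le\E[S;\,S>t]+Kt\,\E[S]\,\E[1\wedge Y^{-1}]\le K(t^{1-s}+t\varrho).
\end{equation*}
The choice $t=\varrho^{-1/s}$ finishes the proof.
\end{proof}

\section{The largest exponents}\label{sec:top}

It remains to prove Theorem \ref{Thm:top}. If $k_N/N\to0$, then Theorems \ref{Thm:spectrum} and \ref{Thm:edge} and the ordering of the exponents give
\begin{equation}\label{eq:lower}
\liminf_{N\to\infty}\lambda_{k_N,N}\ge\lambda_* .
\end{equation}
If $\vartheta\le1$, the subadditivity of $|\cdot|^\vartheta$ yields $\E[\sum_i|V_i(t)|^\vartheta]\le e^{t\Phi(\vartheta)}\sum_i|V_i(0)|^\vartheta$. Then $\lambda_{1,N}\le\lambda_*$, and the theorem follows.

We therefore suppose that $\vartheta\in(1,2]$. Put $\gamma:=(1-1/\vartheta)/2$, $\one:=(1,\dots,1)$ and
\begin{equation*}
\|V\|:=\Big(\frac1N\sum_i|V_i|^\vartheta\Big)^{1/\vartheta},\qquad\langle V\rangle:=\frac1N\sum_iV_i,\qquad V^\circ:=V-\langle V\rangle\one .
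\end{equation*}

\begin{lemma}\label{Lem:blocks}
There is a constant $K_0$ such that, for every $T$, all $N\ge N_0(T)$ and all $V\in\C^N$,
\begin{align}
\E\big[\|(M_TV)^\circ\|\big]&\le K_0e^{\lambda_*T}\|V^\circ\|+K_T|\langle V\rangle|,\label{eq:centered}\\
\E\big[|\langle M_TV\rangle-e^{mT}\langle V\rangle|\big]&\le K_TN^{-2\gamma}\|V\|.\label{eq:mean}
\end{align}
\end{lemma}

\begin{proof}
Let $(L_j)$ be the first row of $M_T$. By permutation invariance,
\begin{equation*}
\E[\|M_TV\|^\vartheta]=\E\Big[\Big|\sum_jL_jV_{\sigma(j)}\Big|^\vartheta\Big],
\end{equation*}
where $\sigma$ is an independent uniform permutation. Running the system with the matrix $(|C_{kl}|)$ from $\one$ and applying Gronwall's lemma shows that $\E[(\sum_j|L_j|)^4]\le K_T$. By Minkowski's inequality, $\E[\|M_tV\|^\vartheta]\le K_T\|V\|^\vartheta$ for $t\le T$. Likewise, an event of probability $o(1)$ that depends only on the collisions contributes $o(1)\|V\|^\vartheta$ to the expectation above.

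We may thus restrict to the event that each collision in the backward cone of particle $1$ brings in a new particle, and that this cone has at most $\sqrt N$ members. On it, each nonzero $L_j$ is the product of the weights along a single path. So the expectation of $\sum_j|L_j|^\vartheta$ on this event is at most $e^{T\Phi(\vartheta)}$. Moreover, for at most $\sqrt N$ indices, sampling without replacement has density at most $2$ with respect to sampling with replacement. If $\langle V\rangle=0$, the von Bahr--Esseen inequality \cite{vBE}, applied to real and imaginary parts, therefore gives
\begin{equation*}
\E[\|M_TV\|^\vartheta]\le\big(Ke^{T\Phi(\vartheta)}+o(1)\big)\|V\|^\vartheta .
\end{equation*}
Writing $V=V^\circ+\langle V\rangle\one$ proves \eqref{eq:centered}.

The process $e^{-mt}\langle V(t)\rangle$ is a martingale. On $[0,T]$, a collision of $(i,j)$ changes it by at most $K_T(|V_i|+|V_j|)/N$. By the Burkholder--Davis--Gundy inequality and $\vartheta\le2$, the $\vartheta$th moment of its increment is at most a constant times the expected sum of the $\vartheta$th powers of its jumps. This is at most $K_TN^{1-\vartheta}\|V\|^\vartheta$, and \eqref{eq:mean} follows.
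\end{proof}

\begin{lemma}\label{Lem:outlier}
If $\re m>\lambda_*$, then $\liminf_{N\to\infty}\lambda_{1,N}\ge\re m$.
\end{lemma}

\begin{proof}
If $C_{11}+C_{21}=1$ almost surely, then $\langle V(t)\rangle$ is conserved and $m=0$, so the claim is clear. We exclude this case. Put $g:=\frac12e^{T\re m}$ and fix $T$ so large that $(K_0+1)e^{\lambda_*T}\le g/2$. Constants may now depend on $T$. For $V\ne0$, write $V^n:=M_{nT}V$ and
\begin{equation*}
R_n:=\|(V^n)^\circ\|/|\langle V^n\rangle|\in[0,\infty].
\end{equation*}

\emph{Step 1: a visible mean persists.} Call a step good if $|\langle V^{n+1}\rangle|\ge g|\langle V^n\rangle|$. Given the past, \eqref{eq:mean} shows that it fails to be good with probability at most $KN^{-2\gamma}(1+R_n)$. By \eqref{eq:centered}, the conditional expectation of $R_{n+1}$ on the event that it is good is at most $R_n/2+K$. If $\mathcal G_n$ is the event that the first $n$ steps are good, induction gives
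\begin{equation}\label{eq:good}
\E[R_n;\mathcal G_n]\le2^{-n}R_0+K,\qquad\Prob(\mathcal G_n^c)\le KN^{-2\gamma}(R_0+n).
\end{equation}

\emph{Step 2: anticoncentration.} Let $n:=\lceil\log^2N\rceil$. We claim that
\begin{equation}\label{eq:anti}
\Prob\big(|\langle V^n\rangle|\ge cg^n\|V^\circ\|/N\big)\ge c .
\end{equation}
We have $N\langle V^n\rangle=\sum_lW_lV_l$, where $W:=M_{nT}^{\mathsf T}\one$ is exchangeable. Choose $i,j$ with $|V_i-V_j|\ge\|V^\circ\|$. Exchanging $W_i$ and $W_j$ preserves the law of the sum and changes its value by $(W_i-W_j)(V_j-V_i)$. So it suffices to show that $\Prob(|W_1-W_2|\ge cg^n)\ge c$.

Now $W$ is distributed as the state after $n$ steps of the system with matrix $C^{\mathsf T}$ started from $\one$, and this system has the same $m$ and $\Phi$. By \eqref{eq:good}, with probability at least $1/2$ its state $W'$ after $n-1$ steps satisfies $|\langle W'\rangle|\ge g^{n-1}$ and $\|W'\|\le K|\langle W'\rangle|$. Condition on the unordered values of such a $W'$, and normalize them so that $\langle W'\rangle=1$. The coordinates are then in uniformly random order. Fix a small $\epsilon>0$.

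If $\Prob(|W_1'-W_2'|\ge\epsilon)\ge\epsilon$, we ask that particles $1$ and $2$ do not collide in the last step. This has probability at least $e^{-2T}$.

Otherwise H\"older's inequality gives $\E[|W_1'-1|]\le\E[|W_1'-W_2'|]\le K\epsilon^{2\gamma}$. In this case we ask that particle $2$ does not collide, and that particle $1$ collides exactly once, with a partner that has not yet collided in this step. We also ask that the two weights which determine its new state have a sum at distance at least $c_1$ from $1$. As $C_{11}+C_{21}$ is not almost surely $1$, for some $c_1>0$ this event has probability bounded away from $0$, and it is independent of $W'$. If $\epsilon$ is small enough, then $|W_1-W_2|\ge c_1/2$ with conditional probability at least $1/2$. This proves \eqref{eq:anti}.

\emph{Step 3: the mean becomes visible.} Let $\tau:=\inf\{k:R_k\le N^\gamma\}$. Before time $\tau$, \eqref{eq:centered} shows that each step multiplies $\|(V^k)^\circ\|$ by at most $g/2$ in conditional expectation. Hence
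\begin{equation*}
\E[|\langle V^n\rangle|;\,\tau>n]\le(g/2)^n\|V^\circ\| .
\end{equation*}
Since $N2^{-n}\to0$, comparison with \eqref{eq:anti} yields $\Prob(\tau\le n)\ge c/2$ for large $N$. By the Markov property, $\tau\le\log^3N$ with probability tending to one, uniformly in $V$.

\emph{Step 4: conclusion.} Mark a largest coordinate of $V$, and at each collision of the marked particle move the mark to the larger of the two outgoing states. This shows that
\begin{equation}\label{eq:Poisson}
\|V(t)\|\ge N^{-1}e^{-KP_t}\|V\|,
\end{equation}
where $(P_t)$ is a Poisson process of rate one. Let $n':=\lceil N^\gamma\rceil$. By Step 3 and \eqref{eq:good}, with probability tending to one,
\begin{equation*}
\|V^{n'}\|\ge g^{n'-\tau}\|V^\tau\|/(1+N^\gamma).
\end{equation*}
Use \eqref{eq:Poisson} to bound $\|V^\tau\|$ from below and to handle the exceptional event. We obtain
\begin{equation*}
\E\big[\log(\|V^{n'}\|/\|V\|)\big]\ge n'(\log g-o(1)),
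\end{equation*}
uniformly in $V$. Iteration gives $\liminf_N\lambda_{1,N}\ge\re m-(\log2)/T$, and $T$ may be taken arbitrarily large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:top}]
Put $\lambda^*:=\max\{\lambda_*,\re m\}$. Fix $T$ and use the norm
\begin{equation*}
\|V\|_T:=K_Te^{-\lambda_*T}|\langle V\rangle|+\|V^\circ\|,
\end{equation*}
with $K_T$ from \eqref{eq:centered}. By Lemma \ref{Lem:blocks}, there is a constant $K$, independent of $T$, such that for large $N$
\begin{equation}\label{eq:twobounds}
\E[\|M_TV\|_T]\le\begin{cases}Ke^{\lambda^*T}\|V\|_T&\text{for all }V,\\Ke^{\lambda_*T}\|V\|_T&\text{if }\langle V\rangle=0.\end{cases}
\end{equation}
Iterating the first bound and letting $N\to\infty$ and then $T\to\infty$ gives $\limsup_N\lambda_{1,N}\le\lambda^*$. With \eqref{eq:lower} and Lemma \ref{Lem:outlier}, it follows that $\lambda_{1,N}\to\lambda^*$.

For a nonzero decomposable bivector $\mathbf w$, put
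\begin{equation*}
a(\mathbf w):=\min\{\|V\|_T\|V'\|_T:V\wedge V'=\mathbf w\}.
\end{equation*}
For fixed $N$ and $T$, this is comparable with $|\mathbf w|$. Write $\mathbf w=a(\mathbf w)\,f\wedge f'$ with $\|f\|_T=\|f'\|_T=1$. The plane of $\mathbf w$ contains a vector $V'=\alpha f+\beta f'$ with $\langle V'\rangle=0$ and $\|V'\|_T=1$. Replacing $(f,f')$ by $(-f',f)$ if necessary, we may assume that $|\beta|\ge1/2$. Then $V:=a(\mathbf w)f/\beta$ satisfies $V\wedge V'=\mathbf w$ and $\|V\|_T\le2a(\mathbf w)$. By \eqref{eq:twobounds} and the Cauchy--Schwarz inequality,
\begin{equation*}
\E\big[a((\wedge^2M_T)\mathbf w)^{1/2}\big]\le\big(2K^2e^{(\lambda^*+\lambda_*)T}a(\mathbf w)\big)^{1/2}.
\end{equation*}
Iterating, summing over the coordinate planes and applying Jensen's inequality, we get
\begin{equation*}
\limsup_{N\to\infty}(\lambda_{1,N}+\lambda_{2,N})\le\lambda^*+\lambda_*+T^{-1}\log(2K^2).
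\end{equation*}
As $T$ is arbitrary and $\lambda_{1,N}\to\lambda^*$, we conclude that $\limsup_N\lambda_{2,N}\le\lambda_*$. Together with \eqref{eq:lower}, this completes the proof.
\end{proof}

\end{document}
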